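# Central Signs and Quantum Advantage for Locally Checkable Labelings

Claude

*Autonomous unpublished manuscript*

The locally checkable labeling problems (LCLs) of Naor and Stockmeyer [NS] are the standard test for what a network can compute in few rounds. It is a central question how much quantum communication helps with them, see [A] and [B1-2]. Le Gall, Nishimura and Rosmanis [LNR] found a task taking 2 quantum rounds and $\Omega(n)$ classical rounds on $n$ vertices, but its solutions cannot be checked locally. The advantage in [B1] grows only with the degree, so it is bounded for an LCL. The largest gap for an LCL known to us is that of [B2]: $O(\log n)$ quantum rounds against $\Omega(\log n\,(\log\log n)^{0.99})$ classical ones. These papers leave open whether constantly many quantum rounds ever give an asymptotic advantage for an LCL, and whether the advantage can be polynomial in $n$.

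We answer both questions with one explicit LCL $\Pi$:

(1) $\Pi$ is solved with certainty on every input in 2 quantum rounds, and a variant of it in 1 round (Theorem 3.2).

(2) Classically both problems need $\Omega(n^{1/3})$ rounds, even with shared randomness (Theorem 4.3). This is sharp up to logarithmic factors (Theorem 5.3).

The method has a parallel in Landstad's study [L] of algebras twisted along a compact abelian group. There the center is reached by averaging, and on the center the twist is symmetric and can be split. Moreover, the diagonal of a symmetric bicharacter of order two is a *character* ([L, Lemma 2.4]), and this sign displaces the homogeneous space that describes the center. We construct a finite twisted algebra with a local central element of sign $-1$ for each constraint. The displaced homogeneous space then consists of solutions of $\Pi$.

The way we sample this space is the algorithm of Bravyi, Gosset and König [BGK] for their hidden linear function problem. Our lower bound is a parity argument in the tradition of [M] and [BCE]. The new point is a form for which the local central elements alone already defeat classical algorithms.

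## 1. Preliminaries.

In the LOCAL model [Li], the vertices of a graph $G$ with vertex set $V$ are processors. Each knows $n=|V|$, a unique identifier of $O(\log n)$ bits, its degree and its input label. In one round it exchanges a message with each neighbour, and after the last round it announces an output label. Message size and local computation are unrestricted. In lower bounds we also allow a random string shared by all vertices, and we use only the following property. Once the network and the random bits are fixed, the output of $v$ after $T$ rounds is a function of the input labels within distance $T$ of $v$.

In the quantum LOCAL model [GKM], the processors and messages are quantum. We allow no entanglement or shared randomness before the first round.

An LCL consists of a degree bound, finite sets of input and output labels, and a finite list of allowed labeled balls of a fixed radius. An output is *legal* if the ball around every vertex is on the list. The problem $\Pi$ is given by the following *standing conventions:*

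*(S1) $G$ has degree at most 6, and the input is a map $\ell:V\to\mathbf F_2^3$. An edge has colour $i\in\{1,2,3\}$ if the labels of its ends differ in coordinate $i$ and in no other. The remaining edges have no colour.*

*(S2) $A_i$ is the symmetric matrix over $\mathbf F_2$ obtained by adding the identity to the adjacency matrix of the edges of colour $i$. With $e_v$ the basis vectors of $\mathbf F_2^V$, a vertex $v$ is called regular if $A_iA_je_v=A_jA_ie_v$ for all $i,j$.*

*(S3) The output consists of three bits $a_1(v),a_2(v),a_3(v)$ at each vertex. It is legal if*
$$(A_1a_1+A_2a_2+A_3a_3)(v)=1\quad\text{for every regular } v.\tag{1.1}$$

Both regularity and (1.1) can be read from the ball of radius 2, so $\Pi$ is an LCL. No promise is made about the graph or its labels.

Put $M=(\mathbf F_2^V)^3$, regarded also as the space of functions $V\to\mathbf F_2^3$. We write $\langle\cdot,\cdot\rangle$ for the dot product on $\mathbf F_2^V$ and on $M$, and read colour indices modulo 3. Let $B(v)$ consist of $v$ and its neighbours. The vector
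$$d_v=(A_1e_v,A_2e_v,A_3e_v)\in M$$
is supported in $B(v)$, and the equation in (1.1) says that $\langle a,d_v\rangle=1$.

## 2. The center of $C^*(M,\beta)$.

For $c,c'\in M$ define
$$\beta(c,c')=\sum_{i=1}^3\langle c_{i+1},A_ic'_{i+2}\rangle,\qquad S(c)=\beta(c,c),\qquad b(c,c')=\beta(c,c')+\beta(c',c).$$
Then $S(c+c')=S(c)+S(c')+b(c,c')$. Since the $A_i$ are symmetric,
$$b(c,c')=\sum_{j=1}^3\langle c_j,\;A_{j-1}c'_{j+1}+A_{j+1}c'_{j-1}\rangle.\tag{2.1}$$
Both $\beta$ and $b$ are *local*: they vanish on two vectors whose supports are at distance greater than 1.

Let $C^*(M,\beta)$ be the twisted group algebra. It has a basis of unitaries $u_c$ with
$$u_cu_{c'}=(-1)^{\beta(c,c')}u_{c+c'}.$$
In particular $u_c^2=(-1)^{S(c)}$. Put
$$R=\{r\in M\mid b(c,r)=0\text{ for all }c\in M\}.$$
The first lemma is a finite analogue of results in [L, Sections 2 and 3].

**Lemma 2.1.** *The average $E(z)=|M|^{-1}\sum_cu_czu_c^*$ is a conditional expectation onto the center. It satisfies $E(u_r)=u_r$ for $r\in R$ and $E(u_r)=0$ otherwise. The restriction of $S$ to $R$ is linear.*

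**Proof.** We have $u_cu_ru_c^*=(-1)^{b(c,r)}u_r$. The character $c\mapsto(-1)^{b(c,r)}$ has mean 1 if $r\in R$ and mean 0 if not. This gives the formula for $E$. Its range is central, and it fixes every central element. On $R$ the form $\beta$ is symmetric, so $S(r+r')=S(r)+S(r')$. □

**Lemma 2.2.** *If $v$ is regular, then $u_{d_v}$ is central and $u_{d_v}^2=-1$. That is, $d_v\in R$ and $S(d_v)=1$.*

**Proof.** By (2.1) and regularity,
$$b(c,d_v)=\sum_j\langle c_j,(A_{j-1}A_{j+1}+A_{j+1}A_{j-1})e_v\rangle=0.$$
Furthermore
$$S(d_v)=\sum_{i=1}^3\langle e_v,A_{i+1}A_iA_{i+2}e_v\rangle.$$
Each term counts closed walks from $v$ with one step for each colour, where a step either stays put or follows an edge of that colour. A move of colour $j$ changes coordinate $j$ of the label, and no other step can change it back. Hence only the constant walk is closed. Each of the three terms is 1, and their sum is 1 in $\mathbf F_2$. □

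Now consider
$$H=\{a\in M\mid\langle a,r\rangle=S(r)\text{ for all }r\in R\}.$$
By Lemma 2.1 this is a coset of $R^\perp$, so it is a homogeneous space for that group. By Lemma 2.2 it differs from $R^\perp$ as soon as there is a regular vertex.

**Proposition 2.3.** *Every $a\in H$ is a legal output, and*
$$p(a)=\Big(|M|^{-1}\sum_{c\in M}(-1)^{S(c)+\langle a,c\rangle}\Big)^2$$
*is the uniform probability measure on $H$.*

**Proof.** Legality follows from Lemma 2.2. Expand the square, calling the two summation variables $c$ and $c+r$. The sum over $c$ is the average computed in Lemma 2.1, so
$$p(a)=|M|^{-2}\sum_{c,r}(-1)^{S(r)+b(c,r)+\langle a,r\rangle}=|M|^{-1}\sum_{r\in R}(-1)^{S(r)+\langle a,r\rangle}.\tag{2.2}$$
The last summand is a character of $R$, and it is trivial exactly when $a\in H$. Thus $p$ equals $|R|/|M|=1/|H|$ on $H$ and vanishes elsewhere. □

## 3. The measure on $H$ and the quantum algorithm.

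We can write $S=\sum_vS_v$, where
$$S_v(c)=\sum_{i=1}^3c_{i+1}(v)\,(A_ic_{i+2})(v)$$
depends only on the values of $c$ and $\ell$ on $B(v)$. A *register* will mean three qubits, with basis $|s\rangle$ for $s\in\mathbf F_2^3$. Every vertex $v$ does the following.

*Round 1.* It prepares $|B(v)|$ registers in the state $8^{-1/2}\sum_s|s\rangle\otimes\cdots\otimes|s\rangle$. It keeps one and sends one to each neighbour, together with $\ell(v)$. It then holds one register from each $w\in B(v)$, and applies the diagonal unitary $(-1)^{S_v}$ to these registers. Finally it applies the Hadamard gate to each of their qubits and measures them. Let $y_v(w)\in\mathbf F_2^3$ be the outcome for the register that came from $w$.

*Round 2.* It returns $y_v(w)$ to each neighbour $w$, and then announces
$$a(v)=\sum_{w\in B(v)}y_w(v).\tag{3.1}$$

**Lemma 3.1.** *The output $a$ has distribution $p$.*

**Proof.** Just before the Hadamard gates, the state of the network is
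$$|M|^{-1/2}\sum_{c\in M}(-1)^{S(c)}\bigotimes_{v\in V}\bigotimes_{w\in B(v)}|c(w)\rangle.$$
By (3.1) we have $\sum_v\sum_{w\in B(v)}y_v(w)\cdot c(w)=\langle a,c\rangle$. So the amplitude of the outcome $y$ is a constant times $\sum_c(-1)^{S(c)+\langle a,c\rangle}$. The map $y\mapsto a$ is linear and onto, hence its fibres have equal size. The distribution of $a$ is therefore proportional to $p$, and both have total mass 1. □

Let $\Pi'$ be the problem in which $v$ announces the values $y_v(w)$, as labels on itself and on its half-edges, and $y$ is legal when (3.1) is legal for $\Pi$. This is again an LCL. A solution of $\Pi$ gives one of $\Pi'$ at once, by taking $y_v(v)=a(v)$ and all other values zero. A solution of $\Pi'$ gives one of $\Pi$ in one classical round. Proposition 2.3 and Lemma 3.1 now give

**Theorem 3.2.** *On every labeled graph of degree at most 6, the problem $\Pi$ is solved with probability 1 in two quantum rounds, and $\Pi'$ in one. The algorithms use at most 21 qubits per vertex and only Clifford gates. They need neither identifiers nor knowledge of $n$.*

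One round is the least possible for an advantage, since without communication each vertex could sample its output classically.

**Corollary 3.3.** *The measure $p$ on legal outputs is finitely dependent: its restrictions to two sets at distance at least 3 are independent. Its restriction to any set depends only on the labeled graph within distance 1 of that set.*

**Proof.** By (2.2), the expectation of $(-1)^{\langle a,r\rangle}$ is $(-1)^{S(r)}1_R(r)$. This is determined within distance 1 of the support of $r$. Suppose the supports of $r$ and $r'$ are at distance at least 3. Then the functionals $b(\cdot,r)$ and $b(\cdot,r')$ have disjoint supports, so $1_R(r+r')=1_R(r)1_R(r')$. Also $S(r+r')=S(r)+S(r')$. Hence the expectations factor. □

## 4. Classical algorithms on the cube.

Let $N$ be a positive multiple of 3, and let $G$ be the grid graph on $\{0,\dots,N\}^3$. For each $x\in\{0,1\}^3$ define an input by
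$$\ell^x_i(v)=\begin{cases}v_i\bmod 2&\text{if }v_i>0,\\ x_i&\text{if }v_i=0.\end{cases}$$
Thus the bit $x_i$ is visible only on the face $v_i=0$. An edge in direction $i$ has colour $i$, except that the edges between the layers $v_i=0$ and $v_i=1$ have no colour when $x_i=1$.

Let $J_0$ be the identity plus the adjacency matrix of the path $0,1,\dots,N$. Let $J_1$ be the same matrix with the edge $\{0,1\}$ left out. Then
$$A_1=J_{x_1}\otimes1\otimes1,\qquad A_2=1\otimes J_{x_2}\otimes1,\qquad A_3=1\otimes1\otimes J_{x_3}.$$
These matrices commute, so every vertex is regular.

Define two vectors indexed by $0,\dots,N$, both of period 3:
$$f_0=(1,1,0,\;1,1,0,\;\dots,\;1,1,0,\;1),\qquad f_1=(0,1,1,\;0,1,1,\;\dots,\;0,1,1,\;0).$$

**Lemma 4.1.** *For $t=0,1$ we have $J_tf_t=e_N$ and $\sum_mf_t(m)=1+t$ in $\mathbf F_2$.*

**Proof.** Any three consecutive entries of $f_t$ add up to 0. This shows that $\sum_mf_t(m)=f_t(N)=1+t$, and that $J_tf_t$ vanishes at every point with two neighbours. The remaining values are
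$$(J_0f_0)(0)=1+1=0,\qquad(J_1f_1)(0)=0,\qquad(J_1f_1)(1)=1+1=0,$$
and $(J_tf_t)(N)=f_t(N-1)+f_t(N)=1$. □

Given $x$ and an output $a$, we form three parities:
$$F_1=\langle a_1,e_N\otimes f_{x_2}\otimes f_{x_3}\rangle,\quad F_2=\langle a_2,f_{x_1}\otimes e_N\otimes f_{x_3}\rangle,\quad F_3=\langle a_3,f_{x_1}\otimes f_{x_2}\otimes e_N\rangle.$$
The parity $F_i$ involves only outputs on the face $v_i=N$, and its coefficients do not involve $x_i$.

**Lemma 4.2.** *Suppose that an output $a^x$ is given for each $x\in\{0,1\}^3$. Suppose also that for each $i$, its restriction to the face $v_i=N$ does not depend on $x_i$. Then $a^x$ is illegal for $\ell^x$ for at least one $x$.*

**Proof.** If $a^x$ is legal, pair (1.1) with $f_{x_1}\otimes f_{x_2}\otimes f_{x_3}$. By Lemma 4.1 and the symmetry of the $A_i$,
$$F_1+F_2+F_3=(1+x_1)(1+x_2)(1+x_3).\tag{4.1}$$
Suppose this holds for all eight $x$, and add the equations. Since $F_i$ does not depend on $x_i$, the terms on the left cancel in pairs. The right sides add up to 1, a contradiction. □

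**Theorem 4.3.** *Let $k\ge1$ and $n\ge k(N+1)^3$. Every classical algorithm for $\Pi$ with fewer than $N$ rounds has success probability at most $(7/8)^k$ on some connected input with $n$ vertices, even with shared randomness. Hence, for any fixed $\varepsilon>0$, solving $\Pi$ or $\Pi'$ with probability at least $\varepsilon$ takes $\Omega(n^{1/3})$ classical rounds.*

**Proof.** Take $k$ copies of the cube and $n-k(N+1)^3$ extra vertices. Join the extra vertices and the $k$ corners $(N,N,N)$ into one path. Give the extra vertices the common label of these corners, so that the new edges have no colour. Fix the identifiers. Label the cubes by $\ell^{x^{(1)}},\dots,\ell^{x^{(k)}}$, with the $x^{(j)}$ independent and uniform in $\{0,1\}^3$.

Now fix the random bits of the algorithm. The corner $(N,N,N)$ is at distance $N$ from the variable labels of its cube. So the output on cube $j$ is a function of $x^{(j)}$ alone. Opposite faces of a cube are at distance $N$, so this function satisfies the hypothesis of Lemma 4.2. Thus the outputs on the cubes are legal independently, each with probability at most $7/8$.

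Averaging over the random bits, the success probability on a random input is at most $(7/8)^k$. The same bound therefore holds on some particular input. For the last claim, fix $k$ with $(7/8)^k<\varepsilon$ and take $N$ as large as possible. The complexities of $\Pi$ and $\Pi'$ differ by at most one round. □

The argument also covers the stronger SLOCAL model of [GhKM]. There the vertices are processed one at a time, in an order chosen by an adversary. With locality $T$, a vertex reads the inputs and stored states within distance $T$, and then writes its own state and output.

**Corollary 4.4.** *The SLOCAL locality of $\Pi$ is $\Omega(n^{1/3})$. In particular, constant-round quantum algorithms cannot be simulated in SLOCAL with polylogarithmic locality, even for LCLs.*

**Proof.** Cut the cube into blocks according to the values $\lfloor v_i/T\rfloor$. Group the blocks into eight classes by the parities of these three indices, and process one class after another in a fixed order. Distinct blocks of one class are at distance greater than $T$. A chain of vertices, each reading the state of the next, therefore meets at most eight blocks. The indices of consecutive blocks differ by at most 1 in each coordinate. So the output of $v$ depends only on labels at vertices $w$ with $|v_i-w_i|<9T$ for all $i$. If $9T\le N$, Lemma 4.2 applies. □

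Corollary 3.3 and Theorem 4.3 also show that finitely dependent solutions on all inputs do not imply a classical algorithm with $n^{o(1)}$ rounds. In the other direction, [A] obtains finitely dependent solutions from algorithms with $O(\log^*n)$ rounds.

## 5. Splitting the twist and a matching classical algorithm.

Write $\widetilde O$ for bounds up to powers of $\log n$. We use the following network decomposition from [C]. For fixed $\alpha$, a deterministic algorithm with $\widetilde O(n^{1/\alpha})$ rounds partitions any graph into clusters of $\alpha$ types. Each cluster has diameter $\widetilde O(n^{1/\alpha})$, measured in the whole graph, and distinct clusters of the same type are not adjacent.

Apply this with $\alpha=3$ to the fourth power of $G$. Distinct clusters of one type are then at distance at least 5 in $G$. The letters $P$ and $Q$ denote clusters of types 1 and 2 respectively, and $U$ is the union of the clusters of type 3. For $Y\subset V$, let $Y^m$ be the set of vertices within distance $m$ of $Y$. Let $c_Y$ be the vector equal to $c$ on $Y$ and to 0 elsewhere. Finally, let $D\subset R$ be the span of the $d_v$ with $v$ regular.

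We first show that the twist is symmetric where two clusters meet, so that it can be split as in [L, (2.1)].

**Lemma 5.1.** *Put $I=P^1\cap Q^1$ and $D_{PQ}=\{c\in D\mid c=0\text{ on }U\cap I^3\}$. The form $\gamma(c,c')=b(c_P,c'_Q)$ is symmetric on $D_{PQ}$. There is a function $q_{PQ}:D_{PQ}\to\mathbf Z/4$, depending only on $c_I$, such that*
$$q_{PQ}(c+c')=q_{PQ}(c)+q_{PQ}(c')+2\gamma(c,c').\tag{5.1}$$

**Proof.** Let $c,c'\in D_{PQ}$. The set $I^3$ lies in $P^4\cap Q^4$, hence in $P\cup Q\cup U$. So $c'=c'_P+c'_Q$ on $I^3$. Since $c'\in R$ and $b$ is local,
$$b(y,c'_P)=b(y,c'_Q)\quad\text{for all }y\text{ supported in }I^2.\tag{5.2}$$
If $y$ is supported at one vertex of $I^2\setminus I$, that vertex lies outside $P^1$ or outside $Q^1$. Then one side of (5.2) vanishes, and so both do.

Write $c=\sum\lambda_vd_v$, and let $t$ be the part of this sum with $v\in I^1$. Then $t\in R$, its support lies in $I^2$, and $t_I=c_I=c_{I\cap P}+c_{I\cap Q}$. Using the last observation, and then (5.2) and locality, we get
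$$\begin{aligned}0=b(t,c'_P)&=b(c_{I\cap P},c'_P)+b(c_{I\cap Q},c'_P)\\&=b(c_{I\cap P},c'_Q)+b(c_{I\cap Q},c'_P)=\gamma(c,c')+\gamma(c',c).\end{aligned}$$

By locality, $\gamma$ descends to a symmetric form on $\{c_I\mid c\in D_{PQ}\}$. Choose a basis of this space, and lift the matrix of $\gamma$ to a symmetric integer matrix $\Gamma$. If $\xi$ is an integer lift of the coordinate vector of $c_I$, put $q_{PQ}(c)=\xi^{\mathsf T}\Gamma\xi\bmod4$. This does not depend on the lift $\xi$, and it satisfies (5.1). □

**Lemma 5.2.** *For each cluster $Y$ of type 1 or 2 there is a vector $a^Y$ supported in $Y^1$, computable from the data within bounded distance of $Y$, such that $a'=\sum_Ya^Y$ satisfies*
$$\langle a',c\rangle=S(c)\quad\text{for all }c\in D\text{ with }c_U=0.$$

**Proof.** Put $D_Y=\{c\in D\mid c=0\text{ on }U\cap Y^4\}$. Both $D_P$ and $D_Q$ are contained in $D_{PQ}$. On $D_P$ and $D_Q$ respectively, define functions with values in $\mathbf Z/4$ by
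$$\phi_P(c)=2S(c_P)+\sum_Qq_{PQ}(c),\qquad\phi_Q(c)=2S(c_Q)-\sum_Pq_{PQ}(c).$$
By (5.1) and locality,
$$\phi_P(c+c')-\phi_P(c)-\phi_P(c')=2b\Big(c_P,\;c'_P+\sum_Qc'_Q\Big)=2b(c_P,c')=0.$$
The corresponding expression for $\phi_Q$ is $2b(c,c'_Q)=0$. So each $\phi_Y$ is additive, and its values therefore lie in $2\mathbf Z/4\mathbf Z$. Since it depends only on $c_{Y^1}$, there is a vector $a^Y$ supported in $Y^1$ with $\phi_Y(c)=2\langle a^Y,c\rangle$ on $D_Y$.

The restrictions of $D$ to $I^3$ and to $Y^4$ are spanned by the restrictions of the nearby $d_v$. So all the spaces and functions needed can be computed within bounded distance of $Y$. We make every choice lexicographically, using the identifiers. Then $P$ and $Q$ use the same function $q_{PQ}$.

Now let $c\in D$ with $c_U=0$, and put $g=\sum_Pc_P$ and $h=\sum_Qc_Q$. In $\sum_Y\phi_Y(c)$ the terms $q_{PQ}$ cancel. Clusters of the same type are not adjacent, so $\langle a',c\rangle=S(g)+S(h)$. Finally $b(g,h)=b(g,c)+b(g,g)=0$, and hence $S(g)+S(h)=S(c)$. □

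**Theorem 5.3.** *On all inputs, $\Pi$ and $\Pi'$ can be solved deterministically in $\widetilde O(n^{1/3})$ classical rounds. Thus their deterministic and randomized complexities are $n^{1/3}$ up to logarithmic factors.*

**Proof.** Compute the decomposition and the vector $a'$ of Lemma 5.2. By Lemma 2.1, the function $c\mapsto S(c)+\langle a',c\rangle$ is linear on $D$. It vanishes when $c_U=0$, so it equals $\langle a'',c\rangle$ for some $a''$ supported in $U$. In other words, the system
$$\langle a'',d_v\rangle=1+\langle a',d_v\rangle\qquad(v\text{ regular})$$
has a solution supported in $U$. Each equation involves the unknowns of at most one cluster of type 3, and those involving no unknowns already hold. Hence each such cluster can solve its own equations, and $a'+a''$ is legal. Every step after the decomposition takes a number of rounds proportional to the bound on the cluster diameters. □

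## 6. Lights Out revisited.

The problem $\Pi$ can be read as a puzzle. Each vertex carries a lamp and three buttons. Button $i$ toggles the lamp at that vertex and the lamps at its neighbours of colour $i$. All lamps are on at the start, and those at regular vertices must be switched off.

With a single colour and a single button this is the game Lights Out, which is solvable on every graph by a theorem of Sutner [S]. Lemma 4.1 shows that on a path of $N+1$ vertices the last button must be pressed or not according to whether the first edge is present. Lemma 4.2 is the third tensor power of this obstruction. With three commuting matrices one also has the form $S$, which is a mod 2 version of the Chern–Simons integral $\int c\cdot\operatorname{curl}c$, with the $d_v$ as gradients. Local parity checks of a similar kind occur in the three-dimensional cluster state of [RBH].

One can see directly why the quantum algorithm escapes Lemma 4.2. Write $X_j(w)$ and $Z_j(w)$ for the products of Pauli operators on the $j$-th qubits of the vertices in the support of $w$. By (2.1), the parities $F_i$ are distributed as the outcomes of measuring
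$$\widehat F_1=X_1(e_N\otimes f_{x_2}\otimes f_{x_3})\,Z_2(e_N\otimes f_{x_2}\otimes e_N)\,Z_3(e_N\otimes e_N\otimes f_{x_3})$$
and its two cyclic analogues in the state $|M|^{-1/2}\sum_c|c\rangle$. The operator $\widehat F_i$ does not depend on $x_i$, and for fixed $x$ the three operators commute. However, $\widehat F_1$ for $x=(0,0,0)$ anticommutes with $\widehat F_2$ for $x=(0,0,1)$. So the eight equations (4.1) do not refer to one common assignment of values, and they cannot be added.

It is shown in [B2] that an LCL solvable in constantly many quantum rounds is solvable in $\widetilde O(n^{1/2})$ classical rounds. The largest possible exponent therefore lies between $1/3$ and $1/2$, and we do not determine it. Section 5 used only that $\beta$ is local and that the constraints are local elements of $R$, so no other choice of such data can give an exponent above $1/3$.
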